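\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{re}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}
\title{\bf On the ill-posedness in $L^2$ of the periodic fifth order Kadomtsev-Petviashvili I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We prove that the fifth order KP-I equation
$\partial_tu+\alpha\partial_x^3u+\partial_x^5u+\partial_x^{-1}\partial_y^2u+uu_x=0$,
which is globally well-posed in $L^2(\R^2)$, is ill-posed in $L^2(\T^2)$. There are arbitrarily small continuous data, lying in $H^{s,0}$ for all $s<\frac12$, from which a continuum of solutions emanates. Each of them conserves the mass and is a strong limit of smooth solutions. Hence the flow of smooth solutions has no continuous extension to $L^2$, even with values in the distributions. The result holds on the square torus for every rational $\alpha$, and for almost every choice of $\alpha$ and of the period in $y$. The proof uses infinitely many nearly resonant triples with a common low frequency. All other interactions are controlled by a Gevrey estimate with respect to a word length on the frequency lattice.

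\section{Introduction}

This paper concerns the initial value problem (IVP) of the fifth order KP-I equation
\begin{equation}\label{KP}
\left\{\begin{array}{l}
\partial_tu+\alpha\partial_x^3u+\partial_x^5u+\partial_x^{-1}\partial_y^2u+u\partial_xu=0,\\
u(0,x,y)=u_0(x,y),\qquad (x,y)\in\T^2_\gamma=(\R/2\pi\Z)\times(\R/2\pi\gamma^{-1}\Z),
\end{array}\right.
\end{equation}
where $\alpha\in\R$ and $\gamma>0$. It describes long waves of Kawahara type with weak transverse variation. Data and solutions are real valued and have mean zero in $x$.

Let us first recall the structure of the equation. Write $u=\sum\hat u(k)e^{i(x\xi+y\mu)}$, where $k=(\xi,\mu)\in\Z\times\gamma\Z$ and $\xi\neq0$. The dispersive function is $\omega(k)=\xi^5-\alpha\xi^3+\mu^2/\xi$. For $k_3=k_1+k_2$, the resonance function $\Omega(k_1,k_2)=\omega(k_3)-\omega(k_1)-\omega(k_2)$ is
\begin{equation}\label{res}
\Omega(k_1,k_2)=\frac{\xi_1\xi_2}{\xi_3}\Big(\xi_3^2\big[5(\xi_1^2+\xi_1\xi_2+\xi_2^2)-3\alpha\big]-\Big(\frac{\mu_1}{\xi_1}-\frac{\mu_2}{\xi_2}\Big)^2\Big).
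\end{equation}
Its two terms can cancel, which is the basic difficulty of KP-I equations. Smooth solutions conserve the mass $\|u\|_{L^2}^2$ and a Hamiltonian. To interpolate between these two levels, Chen, Li and Miao \cite{CLM} introduced the spaces $E_s$ with norm
$$\|f\|_{E_s}=\big\|(1+\xi^2+|\mu/\xi|)^s\hat f\big\|_{2}.$$
Thus $E_0=L^2$ and $E_1$ is the energy space. For $s\ge0$ we have $E_s\subset H^{2s,0}$, where $\|f\|_{H^{s,0}}=\|(1+|\xi|)^s\hat f\|_2$.

On $\R^2$, Saut and Tzvetkov \cite{ST} proved global well-posedness for data of finite energy and asked whether it holds in $L^2$. Local well-posedness in $E_s$ for $0<s\le1$ was obtained in \cite{CLM}. Li and Xiao \cite{LX} then answered the question affirmatively, and negative indices were reached in \cite{GHF,LYZ,KSS}. For $\alpha=0$, Kinoshita, Sanwal and Schippa \cite{KSS} also proved well-posedness in $L^2(\R\times\T)$.

We now turn to the torus, where the third order KP-II equation is well-posed in $L^2$ by Bourgain's theorem \cite{Bou}. Periodic KP-I equations were studied in \cite{ST2,IK}. Global well-posedness in the energy space is due to Robert \cite{Rob1} for \eqref{KP} with $\alpha=0$, and to Bozgan and Radu \cite{BR} for the third order equation. In the negative direction, the flow is not $C^2$ \cite{KSS}, and on a particular irrational torus it is not locally uniformly continuous \cite{Rob2}. These results exclude Picard iteration, but they are compatible with well-posedness. Radu \cite{Rad} constructed non-unique singular weak solutions by convex integration. They lie in $H^{s,0}$ for $s<0$ and in $L^p$ for $p<2$, and they exist also on $\R^2$ and for KP-II. To our knowledge, well-posedness of \eqref{KP} in $L^2(\T^2)$ has remained open. We show that it fails.

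\begin{definition}
A \emph{limit solution} of \eqref{KP} is a function $u$ with $u(0)=u_0$ for which there are smooth solutions of the equation on $[0,1]\times\T^2_\gamma$ converging to $u$ uniformly and in $C([0,1];E_s)$ for every $s<\frac14$.
\end{definition}

A limit solution is continuous, solves the equation in distributions, and conserves the mass. Our construction needs an arithmetic condition. Set
$$A=10^4,\qquad \vartheta=\sqrt5/\gamma,\qquad \varkappa=(5-3\alpha)/10 .$$

\begin{definition}
The pair $(\alpha,\gamma)$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] There is $c>0$ such that $\dist(j\vartheta,\Z)\ge cj^{-2}$ for all integers $j\geq1$.
\item[(A2)] There are integers $r\ge3$ and $\beta\ge6$ such that, for every large $n$, some integer $M_n\equiv-1\pmod r$ satisfies
$$A^n\le\log M_n\le2A^n,\qquad \dist\big(\vartheta(M_n^3+\varkappa M_n),\Z\big)\le\frac{(\log M_n)^{\beta-1}}{M_n}.$$
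\end{itemize}
We then let $\mu_n$ be the point of $\gamma\Z$ nearest to $\sqrt5(M_n^3+\varkappa M_n)$.
\end{definition}

\begin{theorem}\label{main}
Let $(\alpha,\gamma)$ be admissible, let $n_0$ be sufficiently large, and put
\begin{equation}\label{data}
u_0=2\sum_{n\ge n_0}a_n\cos\big((M_n+1)x+\mu_ny\big),\qquad a_n=A^{\beta n}M_n^{-1/2}.
\end{equation}
Then \eqref{KP} has pairwise distinct limit solutions $u^\theta$, $0\le\theta\le1$. The solution $u^0$ is $2\pi/r$-periodic in $x$, so that $\widehat{u^0}(t,2,0)=0$. On the other hand, there are $c,C,T>0$ such that
\begin{equation}\label{lower}
|\widehat{u^1}(t,2,0)|\ge c\exp(-Ct^{-1/5}),\qquad 0<t\le T .
\end{equation}
\end{theorem}

As $n_0\to\infty$, the datum \eqref{data} tends to zero uniformly and in every $E_s$ with $s<\frac14$. Verifying admissibility gives the following result.

\begin{theorem}\label{ill}
Assume one of the following:
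\begin{itemize}
\item[(i)] $\alpha$ and $\gamma^2$ are rational and $\gamma\notin\sqrt5\,\mathbb Q$ (for example $\alpha=0$, $\gamma=1$);
\item[(ii)] $\alpha$ is rational and $\gamma$ lies outside a set of measure zero;
\item[(iii)] $\gamma$ satisfies (A1), as $\gamma=1$ and almost every $\gamma$ do, and $\alpha$ lies outside a set of measure zero depending on $\gamma$.
\end{itemize}
Let $X$ be $E_s$ with $s<\frac14$, or $H^{s,0}$ with $s<\frac12$; in particular $X$ may be $L^2(\T^2_\gamma)$. Then there are arbitrarily small $u_0\in X$ and $T=T(u_0)>0$ with the following property. For each $0<t\le T$, uniqueness for \eqref{KP} fails in $C([0,t];X)$, and the map $u(0)\mapsto u(t)$ defined by smooth solutions has no extension which is continuous at $u_0$ from $X$ to $\mathcal D'(\T^2_\gamma)$.
\end{theorem}

\begin{re}
Uniqueness cannot be restored by an auxiliary space, such as a Bourgain space, in a way that keeps continuous dependence on the data. The failure occurs far above the scaling critical space $\dot H^{-2,0}$.
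\end{re}

\begin{re}
We do not claim that the index $\frac14$ is sharp. The range $\frac14\le s<1$ in the scale $E_s$, and the non-admissible parameters, are not settled here.
\end{re}

Let us describe the mechanism. The mode $(M_n+1,\mu_n)$ of the datum is nearly resonant with $(M_n-1,\mu_n)$ and $(2,0)$, which are initially absent. If only these triples are kept and their detuning is ignored, the normalized amplitudes satisfy
$$\dot P_n=-g_nb\bar Y_n,\qquad \dot Y_n=g_nb\bar P_n,\qquad \dot b=\sum g_nP_nY_n,\qquad g_n\sim M_n .$$
Putting $P_n=\delta_n\cos(g_nX)$, $Y_n=\delta_n\sin(g_nX)$ and $b=\dot X$ gives Newton's equation
$\ddot X=\frac12\sum g_n\delta_n^2\sin(2g_nX)$. The force is a Weierstrass function, rough enough for the particle to leave the equilibrium $X=0$ in finite time.

This model is only a guide. The main difficulty is that the $n$th mode may have accidental resonances with other frequencies. We cannot exclude them, and their growth rates could exceed $M_n^{1/2}$, while the rate we exploit is only $(\log M_n)^\beta$. We show that such resonances involve frequencies which are long words in the frequencies of the datum. A Gevrey estimate in the word length keeps those modes so small that their growth does no harm.

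Non-uniqueness caused by a cascade from infinite frequency has been studied for fluid models by Palasek \cite{Pal} and by Coiculescu and Palasek \cite{CP}. The idea of breaking a symmetry of a multiscale datum through ever faster instabilities appears in Coiculescu's work on the Euler equations \cite{Coi}. High-low resonances of \eqref{KP} were exploited in \cite{ST2,Rob2}. We also use normal forms \cite{Sha,BIT}, Gevrey energy estimates with decreasing radius \cite{LO}, and the classical Manley--Rowe relations for three-wave interactions.

We write $a\lesssim b$ if $a\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. The constants may depend on $\alpha,\gamma,r,\beta$, but never on $n_0$ or on the parameters $n_*,h,\Lambda$ introduced below. We put
$$\eps=A^{-n_0}$$
and take $n_0$ large compared with all these constants. The $\ell^p$ norm is denoted by $\|\cdot\|_p$.

The rest of the paper runs as follows. Section 2 treats the arithmetic and classifies the interactions. Section 3 gives uniform bounds for approximate solutions. Section 4 proves the growth of the mode $(2,0)$. Section 5 completes the proofs of the theorems.

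\section{The Resonance Estimates}

\begin{prop}\label{arith}
In each of the cases (i)--(iii) of Theorem \ref{ill}, the pair $(\alpha,\gamma)$ is admissible.
\end{prop}

\begin{proof}
Condition (A1) holds for quadratic irrationals by Liouville's inequality, and for almost every $\vartheta$ by the Borel--Cantelli lemma. We check (A2).

In case (i), $\vartheta=a\sqrt D$ with $a\in\mathbb Q$ and $D$ a positive nonsquare integer. Take positive integers with $x_1^2-Dy_1^2=1$, and let $x_j+y_j\sqrt D=(x_1+y_1\sqrt D)^j$. Then
$$\sqrt D\,y_j=x_j-\frac1{2x_j}+O(y_j^{-3}),\qquad \sqrt D\,y_j^3=x_jy_j^2-\frac{x_j}{2D}+O(y_j^{-1}).$$
Choose $K_0\in\mathbb N$ so that $aK_0/(2D)$ and $a\varkappa K_0$ are integers. If $K$ is a fixed positive multiple of $K_0$ and $M=Ky_j$, it follows that $\dist(\vartheta(M^3+\varkappa M),\Z)=O(1/M)$.

Choose a prime $r\ge3$ not dividing $K_0y_1$, and then $K$ with $Ky_1\equiv-1\pmod r$. Since $x_1+y_1\sqrt D$ is a unit, $y_j$ is purely periodic modulo $r$, say with period $j_0$. The integers $Ky_{1+ij_0}$ are congruent to $-1$, tend to infinity, and have bounded consecutive ratios. This gives (A2) with $\beta=6$.

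For (ii) and (iii) we use the standard second moment method (see \cite{Har}). Let $p$ be a nonconstant integer polynomial with positive leading coefficient, and let $\tau$ be the divisor function. Van der Corput \cite{vdC} proved that
$$\sum_{M\le X,\ p(M)>0}\tau(p(M))\lesssim_p X(\log X)^m$$
for some integer $m=m(p)\geq1$. Given real numbers $e_M$, set, for large $M$,
$$\psi_M=(\log M)^m/M,\qquad \mathcal A_M=\{\theta\in\R/\Z:\dist(\theta p(M)+e_M,\Z)\le\psi_M\}.$$
This set consists of $p(M)$ equally spaced arcs and has measure $2\psi_M$.

Let $M\le M'$ and $g=\gcd(p(M),p(M'))$. The differences between the centres of the arcs of $\mathcal A_M$ and of $\mathcal A_{M'}$ form a progression of step $g/(p(M)p(M'))$, and each occurs $g$ times. The overlap of two arcs is a unimodal function of this difference. Comparing its sum with its integral gives
$$|\mathcal A_M\cap\mathcal A_{M'}|\le4\psi_M\psi_{M'}+2\psi_{M'}\,g/p(M').$$
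Since $p$ is eventually increasing, a given divisor $g$ of $p(M')$ occurs for at most $p(M')/g$ large $M\le M'$. So the last term, summed over $M$, is at most $2\psi_{M'}\tau(p(M'))$.

Now count the $M\equiv-1\pmod3$ with $A^n\le\log M\le2A^n$ and $\theta\in\mathcal A_M$. This count has mean $\sim_p A^{(m+1)n}$ and variance $\lesssim_p A^{(2m+1)n}$. It therefore vanishes on a set of measure $O_p(A^{-n})$, and for almost every $\theta$ it is positive for all large $n$.

For (ii), take $p(M)=K(M^3+\varkappa M)$, $\theta=\vartheta/K$ and $e_M=0$, where $K$ is the denominator of $\varkappa$. For (iii), take $p(M)=M$, $\theta=\vartheta\varkappa$ and $e_M=\vartheta M^3$. In both cases (A2) holds with $r=3$ and $\beta=\max(6,m+1)$.
\end{proof}

From now on $(\alpha,\gamma)$ is admissible. For $k^\pm=(X\pm\zeta,V\pm\eta)$ and $\ell=(2\zeta,2\eta)$, with $\frac12\le\zeta\ll X$, formula \eqref{res} becomes
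\begin{equation}\label{res2}
\Omega(k^-,\ell)=\frac{2\zeta}{X^2-\zeta^2}\Big(\nu^2-\Big(V-\frac{\eta X}{\zeta}\Big)^2\Big),
\end{equation}
where
\begin{equation}\label{nu}
\nu=(X^2-\zeta^2)\sqrt{5X^2+15\zeta^2-3\alpha}=\sqrt5\Big(X^3+\varkappa X+\frac{\zeta^2-1}2X\Big)+O\Big(\frac{\zeta^4}X\Big).
\end{equation}
Put
$$q=(2,0),\qquad k^\pm_{n,\mu}=(M_n\pm1,\mu),\qquad \Omega_{n,\mu}=\Omega(k^-_{n,\mu},q).$$
By (A2), \eqref{res2} and \eqref{nu},
\begin{equation}\label{detune}
|\Omega_{n,\mu_n}|\lesssim A^{(\beta-1)n}\le\eps A^{\beta n}\qquad(n\ge n_0).
\end{equation}

\medskip\noindent{\bf The word length.}
Fix $n_*>n_0$. Until Section 5, the indices $n,m$ lie in $[n_0,n_*]$. Let $G$ be the group generated by $(1,0)$ and the vectors $\bc_n=(M_n,\mu_n)$, and let $G^*=\{k\in G:\xi\ne0\}$. Define
$$d(k)=\min\Big\{|j_0|+\sum_nn|j_n|:\ k=(j_0,0)+\sum_nj_n\bc_n,\quad j_0,j_n\in\Z\Big\}.$$
This function is even and subadditive.

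For $m<n$ we have $|\bc_m|\le M_n^{0.001}$. Hence, if a shortest representation of $k\in G^*$ uses only indices $\le n$, then
\begin{equation}\label{word}
|k-j_n\bc_n|\le d(k)M_n^{0.001},\qquad|\xi|\le d(k)M_n,\qquad\Big|\frac\mu\xi-\frac{\mu_n}{M_n}\Big|\lesssim\frac{d(k)M_n^{2.001}}{|\xi|}.
\end{equation}
A representation of length at most $L$ has $O(\sqrt L)$ nonzero coefficients. Their indices and absolute values are at most $L$. Therefore
\begin{equation}\label{count}
\#\{k\in G:d(k)\le L\}\le\exp\big(C\sqrt L\log(2L)\big).
\end{equation}

Our Gevrey weight will be constant on the ranges of lengths where we have no information on $\Omega$. Let
$$\mathcal P=\bigcup_n\big[\tfrac12M_n^{0.9},2M_n^{1.1}\big],\qquad F(s)=\exp\Big(\frac34\int_{[1,s]\setminus\mathcal P}\frac{dt}t\Big),\quad s\ge1 .$$
The proportion of $[1,s]$ occupied by $\mathcal P$, for the measure $dt/t$, is largest at the right endpoints of the intervals. There it is at most $0.21/1.1<\frac15$. Thus
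\begin{equation}\label{F}
s^{3/5}\le F(s)\le s^{3/4},\qquad0\le F'(s)\le\frac{3F(s)}{4s}\quad\text{a.e.}
\end{equation}
In particular $F(s)/s$ decreases, and integration gives
\begin{equation}\label{subadd}
F(s+t)\le F(s)+\tfrac34F(t)\qquad(s\ge t\ge1).
\end{equation}

Put $k^\circ=\pm(M_n,\mu)$ if $k=\pm k^+_{n,\mu}$ or $k=\pm k^-_{n,\mu}$, and put $k^\circ=k$ otherwise. On $G^*$ define
$$\phi(k)=F(d(k^\circ)),\qquad\rho(k)=d(k)^{1000}|\xi|^{0.06}.$$
Then $\phi(k^+_{n,\mu})=\phi(k^-_{n,\mu})$, $|\phi-F(d)|\le1$ and $\rho(k_1+k_2)\lesssim\rho(k_1)\rho(k_2)$. By \eqref{count} and \eqref{F},
\begin{equation}\label{sum}
\sum_{k\in G^*}d(k)^Ke^{-c\phi(k)}\lesssim_{K,c}1\qquad(K,c>0).
\end{equation}

The next proposition is the main structural fact.

\begin{prop}\label{class}
There is a constant $C_0$ with the following property. Let $k_1,k_2$ and $k_3=k_1+k_2$ belong to $G^*$, and let $N=\max|\xi_i|$. Then at least one of the following holds.
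\begin{itemize}
\item[(R)] Up to signs and order, $k_1,k_2,k_3$ are $q,k^-_{n,\mu},k^+_{n,\mu}$ for some $n,\mu$.
\item[(L)] After possibly exchanging $k_1$ and $k_2$, and with $D=\min(d(k_1),d(k_3))$,
\begin{equation}\label{L}
(2d(k_2))^4\le D,\quad N\le D^3,\quad N|\phi(k_3)-\phi(k_1)|+|\xi_2|^{0.53}\le C_0d(k_2)F(D).
\end{equation}
\item[(T)] $N\le C_0\min(\rho(k_1),\rho(k_2))$.
\item[(N)] $N^2\le C_0|\Omega(k_1,k_2)|\min(\rho(k_1),\rho(k_2))$.
\end{itemize}
\end{prop}

\begin{proof}
Write $d_i=d(k_i)$. Assume that $d_2\le d_1$ and that (T) fails. Then $N$ is large and $d_2\le N^{0.001}$.

Fix shortest representations of $k_1$ and $k_2$. If they contain no $\bc_n$, the second coordinates of all three vectors vanish, and \eqref{res} gives $|\Omega|\gtrsim N^4$. So (N) holds. Otherwise let $n$ be the largest index that occurs, and put $M=M_n$. By \eqref{word}, $N\le2d_1M$.

\medskip\noindent{\bf Case A:} $d_1>M^{0.9}$.

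Here $N\le2d_1^{2.12}$ and $d_2\le d_1^{0.01}$. Thus $d_3$, $d(k_1^\circ)$ and $d(k_3^\circ)$ lie in $[d_1/2,2d_1]$, and the first two inequalities of \eqref{L} hold. By \eqref{word} and \eqref{F},
$$|\xi_2|^{0.53}\le d_2M^{0.53}\lesssim d_2F(D).$$
If $d_1\le M^{1.1}$, then $[d_1/2,2d_1]\subset\mathcal P$, so $\phi(k_3)=\phi(k_1)$. If $d_1\ge N$, then \eqref{F} gives $N|\phi(k_3)-\phi(k_1)|\lesssim d_2F(D)$. In both situations (L) holds.

It remains to consider $M^{1.1}<d_1<N$. Then $|\xi_2|\le d_2M\ll N$, so $|\xi_1|\sim|\xi_3|\sim N$. By \eqref{word}, the slopes $\mu/\xi$ of $k_1$ and $k_2$ differ by $O(M^{2.001}N^{0.001})=O(N^{1.9})$. Now \eqref{res} gives $|\Omega|\gtrsim N^4$, and (N) holds.

\medskip\noindent{\bf Case B:} $d_1\le M^{0.9}$.

Now $d_2\le M^{0.002}$. By \eqref{word} we can write $k_i=j_i\bc_n+\ell_i$, where
$$j_3=j_1+j_2,\quad(j_1,j_2)\ne(0,0),\quad|\ell_1|,|\ell_3|\le M^{0.91},\quad|\ell_2|\le M^{0.01}.$$
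Suppose first that no $j_i$ vanishes. Then all $|\xi_i|\ge M/2$, and the slopes of $k_1$ and $k_2$ differ by $O(M^{1.91})$. Hence $|\Omega|\sim|\xi_1\xi_2\xi_3|N^2$, and (N) holds.

Otherwise exactly one $j_i$ vanishes. Permuting $k_1,k_2,-k_3$ and changing all their signs preserves $|\Omega|$. So we may take these vectors to be $k^-,\ell,-k^+$ as in \eqref{res2}, where
$$(X,V)=j\bc_n+(x_0,y_0),\quad j\ge1,\quad\zeta>0,\quad|x_0|,|y_0|,\zeta,|\eta|\le M^{0.91}.$$
The numbers $x_0\pm\zeta$ are integers and $2\eta\in\gamma\Z$. The first coordinate of $\ell_2$ is, up to sign, one of $2\zeta$, $x_0-\zeta$, $x_0+\zeta$. Therefore
\begin{equation}\label{zeta}
\zeta\le|x_0|+M^{0.01}.
\end{equation}
Uniformly in $j$, we have $\nu=\sqrt5j^3M^3(1+o(1))$ and $V-\eta X/\zeta=\sqrt5jM^3(1+o(1))$ as $M\to\infty$. If $j\ge2$, this gives $|\Omega|\gtrsim N^4$.

Let $j=1$. Then $N\sim M$ and $|\Omega|\sim M\zeta|\Delta|$, where, by \eqref{nu},
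$$\Delta=\nu-V+\frac{\eta X}\zeta=\sqrt5(X^3-M^3+\varkappa x_0)+\frac X\zeta\Theta-y_0+O\Big(1+\frac{\zeta^4}M\Big)$$
and
$$\Theta=\frac{\sqrt5}2\zeta(\zeta^2-1)+\eta .$$

\noindent{\bf Subcase B1:} $x_0\ne0$.

The first term of $\Delta$ has size $M^2|x_0|$, and $|x_0|\geq\frac12$. By \eqref{zeta}, the other terms are $O(M\zeta^2+M^{1.91})=O(M^{1.91}|x_0|)$. Hence $|\Omega|\gtrsim M^3$, and (N) holds.

\medskip\noindent{\bf Subcase B2:} $x_0=0$.

Now $\zeta$ is an integer, $\zeta\le M^{0.01}$, and $\zeta\Delta=M\Theta+O(M^{0.92})$. If $(\zeta,\eta)=(1,0)$, then (R) holds. Otherwise
$$|\Theta|\gtrsim\zeta^{-6}\ge M^{-0.06}.$$
This is clear for $\zeta=1$, and follows from (A1) for $\zeta\ge2$. Consequently $N^2/|\Omega|\sim1/|\Theta|\lesssim\rho(k^\pm)$.

To obtain (N), it remains to show that $1/|\Theta|\lesssim\rho(\ell)$. Let $m$ be the largest index in a shortest representation of $\ell$. If there is no such index, or if $d(\ell)>M_m^{0.9}$, then $\zeta\le d(\ell)^3$, and the claim follows. Otherwise $\ell=i\bc_m+O(M_m^{0.91})$ for an integer $i\ne0$. Since $\zeta>0$, we have $i>0$ and hence $\eta>0$. Thus $\Theta\ge\eta\ge\gamma/2$, which finishes the proof.
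\end{proof}

We assign each pair $(k_1,k_2)$ to the first of the classes R, L, T, N whose condition it satisfies. Each class is invariant under exchanging $k_1$ and $k_2$, and under changing both signs. Moreover, the set of ordered pairs in L which satisfy \eqref{L} as written is invariant under
\begin{equation}\label{invol}
(k_1,k_2)\longmapsto(k_3,-k_2).
\end{equation}

\section{The Energy Estimates}

We work with Galerkin approximations. All frequencies are restricted to the set $\{k\in G^*:|\xi|,|\mu|\le\Lambda\}$, where $\Lambda\ge|\bc_{n_*}|+1$. For $v(k)=e^{it\omega(k)}\hat u(k)$ the equation reads
\begin{equation}\label{gal}
\dot v(k)=-\frac{i\xi}2\sum_{k_1+k_2=k}e^{it\Omega(k_1,k_2)}v(k_1)v(k_2).
\end{equation}
Set
$$\delta_n=\frac{a_n}{\sqrt{M_n+1}},\qquad g_n=\sqrt{2(M_n^2-1)},\qquad\sigma_n=g_n\delta_n.$$
Then
\begin{equation}\label{sizes}
\delta_n\sim A^{\beta n}/M_n,\qquad\sigma_n\sim A^{\beta n}\sim\log^\beta(1/\delta_n).
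\end{equation}
We take the initial values
\begin{equation}\label{init}
v(0,\pm k^+_{n,\mu_n})=a_n,\qquad v(0,\pm q)=h\in[0,\delta_{n_*}],
\end{equation}
and zero elsewhere. The system preserves $v(-k)=\overline{v(k)}$ and $\|v\|_2$, so its solution is global.

Split the right side of \eqref{gal} as $\cQ_R+\cQ_L+\cQ_T+\cQ_N$ according to the class of $(k_1,k_2)$. Define
$$B(f,g)(k)=\frac\xi2\sum_{\substack{k_1+k_2=k\\ \text{class N}}}\frac{e^{it\Omega}}\Omega f(k_1)g(k_2),\qquad B=B(v,v),\qquad z=v+B .$$
Then
\begin{equation}\label{nf}
\dot z=\cQ_R+\cQ_L+\cQ_T+2B(\dot v,v).
\end{equation}

To display the resonant part, put
$$b=\frac{z(q)}{\sqrt2},\quad\tilde b=\frac{v(q)}{\sqrt2},\quad P_{n,\mu}=\frac{z(k^+_{n,\mu})}{\sqrt{M_n+1}},\quad Y_{n,\mu}=\frac{-ie^{-it\Omega_{n,\mu}}\overline{z(k^-_{n,\mu})}}{\sqrt{M_n-1}} .$$
In $\cQ_R$ replace each $v(k^\pm_{n,\mu})$ by $z(k^\pm_{n,\mu})$. The resulting error $\cE'$ is supported on $q$, the $k^\pm_{n,\mu}$ and their negatives. Omitting the indices $n,\mu$, we have
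\begin{equation}\label{Eprime}
\begin{split}
|\cE'(k^\pm)|&\lesssim|v(q)|\,|(\xi B)(k^\mp)|,\\
|\cE'(q)|&\lesssim\sum_{n,\mu}\big(|B(k^+)v(k^-)|+|z(k^+)B(k^-)|\big).
\end{split}
\end{equation}
With $\cE=\cQ_L+\cQ_T+2B(\dot v,v)+\cE'$, equation \eqref{nf} becomes
\begin{equation}\label{sys}
\begin{split}
\dot P_{n,\mu}&=-g_n\tilde b\,\bar Y_{n,\mu}+O\big(M_n^{-1/2}|\cE(k^+_{n,\mu})|\big),\\
\dot Y_{n,\mu}&=g_n\tilde b\,\bar P_{n,\mu}-i\Omega_{n,\mu}Y_{n,\mu}+O\big(M_n^{-1/2}|\cE(k^-_{n,\mu})|\big),\\
\dot b&=S+O(|\cE(q)|),\qquad S=\sum_{n,\mu}g_nP_{n,\mu}Y_{n,\mu},
\end{split}
\end{equation}
together with $\dot z(k)=\cE(k)$ at all other $k$ with $\xi>0$.

We use the weights
$$W_t=e^{(2-t)\phi},\qquad w_R=\min(|\xi|,R)^{1/2}\quad(R\ge2).$$

\begin{prop}\label{energy}
For $0\le t\le1$ and $R\ge2$,
\begin{gather}
\|W_tv\|_2+\||\xi|^{0.49}v\|_1\le\eps,\label{boot}\\
\|\rho W_t^{3/4}v\|_1+\|d\,|\xi|^{0.47}v\|_1\lesssim\eps,\label{small}\\
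\|w_Rv\|_1\lesssim\log^\beta R,\qquad\|w_R\xi B\|_1+\|w_R\cE\|_1\lesssim\eps\log^\beta R.\label{wR}
\end{gather}
\end{prop}

\begin{proof}
Since $M_n\ge\exp(A^n)$ and $\phi(k^+_{n,\mu_n})\le n$, the left side of \eqref{boot} is at most $\eps^2$ at $t=0$. We assume \eqref{boot} on an initial interval and improve its right side to $C\eps^2$. The other estimates are obtained along the way.

By \eqref{boot}, $|v|\le\eps W_t^{-\theta}|\xi|^{-0.49(1-\theta)}$ for $0\le\theta\le1$. Taking $\theta=0.8$ and $\theta=0.02$, and using \eqref{sum}, gives \eqref{small}.

\medskip\noindent{\bf Step 1: the multilinear estimates.} For $j=2,3$ put
$$\mathcal M_j(k)=\sum_{l_1+\dots+l_j=k}\frac{\prod_i\rho(l_i)}{\max_i\rho(l_i)}\prod_i|v(l_i)| .$$
Conditions (T) and (N) give
\begin{equation}\label{major}
|\xi B|+|\cQ_T|+|\xi^{-1}\cQ_R|+|\xi^{-1}\cQ_L|\lesssim\mathcal M_2,\qquad|B(\dot v,v)|\lesssim\mathcal M_3 .
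\end{equation}
For the second bound, insert \eqref{gal}. The resulting symbol is $O(\min(\rho(l_1+l_2),\rho(l_3)))$, and $\rho(l_1+l_2)\lesssim\rho(l_1)\rho(l_2)$.

Let $(W,p)$ be one of $(W_t,2)$, $(\phi^{1/2}W_t,2)$, $(|\xi|^{0.49},1)$, $(w_R,1)$. In the first two cases order the $l_i$ so that $d(l_1)$ is largest. In the last two cases order them so that $l_1$ has the largest $|\xi|$. Using \eqref{subadd} in the first two cases, we get
$$W(l_1+\dots+l_j)\lesssim W(l_1)\prod_{i>1}W_t(l_i)^{3/4}.$$
The symbol of $\mathcal M_j$ is at most $\prod_{i>1}\rho(l_i)$. Young's inequality and \eqref{small} now give
\begin{equation}\label{tame}
\|W\mathcal M_2\|_p+\|W\mathcal M_3\|_p\lesssim\eps\|Wv\|_p,\qquad\text{and hence}\qquad\|Wz\|_p\sim\|Wv\|_p .
\end{equation}

\noindent{\bf Step 2: the Gevrey norm.} Let $W=W_t$. From \eqref{nf}, \eqref{major} and \eqref{tame},
\begin{equation}\label{en}
\frac12\frac d{dt}\|Wz\|_2^2+\|\phi^{1/2}Wz\|_2^2=\RE\langle W(\cQ_R+\cQ_L),Wv\rangle+O(\eps\|Wv\|_2^2).
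\end{equation}
Here, in the pairing of $\cQ_R+\cQ_L$ with $B$, the factor $\xi$ has been moved onto $B$.

The class R contributes
$$2\sum_{n,\mu}\big[(M_n+1)W(k^+)^2-(M_n-1)W(k^-)^2-2W(q)^2\big]\IM\big(e^{it\Omega_{n,\mu}}v(q)v(k^-)\overline{v(k^+)}\big).$$
Since $W(k^+)=W(k^-)$, this is $O(\eps\|Wv\|_2^2)$.

For the class L, let $k_2$ be the shorter word. The involution \eqref{invol} conjugates $e^{it\Omega}v(k_1)v(k_2)\overline{v(k_3)}$. Hence this class contributes
$$\frac12\sum\big[\xi_3W(k_3)^2-\xi_1W(k_1)^2\big]\IM\big(e^{it\Omega}v(k_1)v(k_2)\overline{v(k_3)}\big),$$
summed over the pairs in L which satisfy \eqref{L}. For these pairs \eqref{F} gives $|\phi(k_3)-\phi(k_1)|\lesssim d(k_2)D^{-1/4}\lesssim1$. So the bracket is bounded by a constant times
$$\big(|\xi_2|+N|\phi(k_3)-\phi(k_1)|\big)W(k_1)W(k_3)\lesssim d(k_2)|\xi_2|^{0.47}(\phi^{1/2}W)(k_1)(\phi^{1/2}W)(k_3).$$
By \eqref{small} and \eqref{tame}, the contribution is $O(\eps\|\phi^{1/2}Wz\|_2^2)$. It is absorbed by the left side of \eqref{en}, and Gronwall's inequality gives $\|W_tv\|_2\lesssim\eps^2$.

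\medskip\noindent{\bf Step 3: the $\ell^1$ norms.} Let $W=|\xi|^{0.49}$ or $W=w_R$. Under \eqref{L} we have $W(k_3)|\xi_3|\le N^2\le\rho(k_1)$, so $\|W\cQ_L\|_1\lesssim\eps\|v\|_1$. Together with \eqref{Eprime}, \eqref{major} and \eqref{tame}, this gives
$$\|W\xi B\|_1+\|W\cE\|_1\lesssim\eps\|Wv\|_1 .$$
Without its error terms, \eqref{sys} conserves each $|P_{n,\mu}|^2+|Y_{n,\mu}|^2$. Also $W(k^+)\sim W(k^-)$ and $|S|\lesssim\|z\|_1^2$. Therefore
$$\|Wz(t)\|_1\lesssim\|Wz(0)\|_1+\int_0^t\big(\|W\cE\|_1+\|z\|_1^2\big)dt',$$
and Gronwall's inequality gives $\|Wv(t)\|_1\lesssim\|Wv(0)\|_1$.

The choice $W=|\xi|^{0.49}$ closes the bootstrap. The choice $W=w_R$ gives \eqref{wR}, since by lacunarity
$$\|w_Rv(0)\|_1\lesssim1+\sum_{M_n\le R}A^{\beta n}+\sum_{M_n>R}(\log M_n)^\beta(R/M_n)^{1/2}\lesssim\log^\beta R.\qedhere$$
\end{proof}

Write $P_n=P_{n,\mu_n}$ and $Y_n=Y_{n,\mu_n}$. Taking $R=M_n$ in \eqref{wR}, we obtain
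\begin{equation}\label{levels}
|P_n|+|Y_n|\lesssim\delta_n,\qquad\sum_{\mu\ne\mu_n}\big(|P_{n,\mu}|+|Y_{n,\mu}|\big)\lesssim\eps\delta_n,\qquad P_n(0)=\delta_n(1+O(\eps)).
\end{equation}
For the middle estimate, note that the initial values of these pairs come only from $B$, and that $(|P_{n,\mu}|^2+|Y_{n,\mu}|^2)^{1/2}$ changes only through $\cE$.

Next we measure how far the solution is from being $2\pi/r$-periodic. Let $\Pi$ be the restriction to frequencies with $r\nmid\xi$. These include $q$ and $k^-_{n,\mu}$, but not $k^+_{n,\mu}$. Put
$$\|f\|_*=\||\xi|^{-1/2}\Pi f\|_2,\qquad Z^2=\sum_{\xi>0,\ r\nmid\xi}\frac{|z(k)|^2}\xi,\qquad\lambda(s)=s\log^\beta(1/s).$$
We have $Z\lesssim\eps$, and $\lambda$ is increasing in this range. The next proposition says that the errors in the non-symmetric part are small relative to that part, however small it is.

\begin{prop}\label{odd}
For $0\le t\le1$ we have $\|v\|_*\sim Z$ and
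\begin{equation}\label{odderr}
\|\Pi B\|_2\lesssim\eps Z,\qquad\|\cE\|_*\lesssim\eps\lambda(Z).
\end{equation}
\end{prop}

\begin{proof}
If $r\nmid\xi_3$, then $r\nmid\xi_1$ or $r\nmid\xi_2$. Hence a bilinear operator $\mathcal B$ with symbol $O(N^{-1/2}\min(\rho(k_1),\rho(k_2)))$ satisfies
\begin{equation}\label{bil}
\|\Pi\mathcal B(f,g)\|_2\lesssim\|f\|_*\|\rho g\|_1+\|\rho f\|_1\|g\|_* .
\end{equation}
This applies to $B$ and to $|\xi|^{-1/2}\cQ_T$. By \eqref{small}, $\|\Pi B\|_2+\|\cQ_T\|_*\lesssim\eps\|v\|_*$, and so $\|v\|_*\sim Z$. Then \eqref{Eprime} and \eqref{wR} give $\|\cE'\|_*\lesssim\eps Z$. For the two remaining terms we may assume $Z>0$.

Let $f=|v|*|v|$, restricted to $G^*$, so that $|\dot v|\le|\xi|f$. By (N), the estimate \eqref{bil} also gives
$$\|B(\dot v,v)\|_*\lesssim\eps\|f\|_*+\eps^2Z .$$
Take $R=Z^{-2}$. We have $|\xi|^{-1/2}\le1/w_R$, and $w_R(k_1)\le2w_R(k_3)w_R(k_2)$. By \eqref{wR},
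$$\|f\|_*\lesssim\|w_Rv\|_1\|w_R^{-1}\Pi v\|_2\lesssim(\log^\beta R)\big(\|v\|_*+R^{-1/2}\|v\|_2\big)\lesssim\lambda(Z).$$

Finally consider $\cQ_L$. Under \eqref{L} we have $|\xi_3|^{1/2}\le d(k_1)^3N^{-1/2}$, so
$$\|\cQ_L\|_*\lesssim\|d^3v\|_1\|v\|_*+\|v\|_1\|d^3v\|_*\lesssim\eps\big(Z+\|d^3v\|_*\big).$$
Split the last norm at $d=\log^2(1/Z)$. The shorter words contribute $O(Z\log^6(1/Z))$. For the longer words, \eqref{boot} and \eqref{F} give the bound
$$C\sup_{s>\log^2(1/Z)}s^3e^{-s^{3/5}}\lesssim Z .$$
Since $\beta\ge6$, the proof is complete.
\end{proof}

\section{The Growth of the Low Mode}

\begin{theorem}\label{growth}
Let $h=\delta_{n_*}$. There are $c,C>0$ and $T=T(n_0)\in(0,1]$, independent of $n_*$ and $\Lambda$, such that
$$|v(t,q)|\ge c\exp(-Ct^{-1/5}),\qquad0<t\le T .$$
\end{theorem}

\begin{proof}
The subspace $\Pi v=0$ is invariant under \eqref{gal}, so $Z(t)>0$ for all $t$. By \eqref{odderr},
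\begin{equation}\label{start}
|\tilde b-b|\lesssim\eps Z,\qquad Z(0)\sim\delta_{n_*},\qquad Z(0)^2-|b(0)|^2\lesssim\eps^2Z(0)^2 .
\end{equation}
In particular $|Y_n(0)|\lesssim\eps Z(0)$.

\medskip\noindent{\bf Step 1: the reduced system.} By \eqref{sizes} and lacunarity, for small $s>0$,
\begin{equation}\label{lac}
\sum_{\delta_n\ge s}\sigma_n\lesssim\log^\beta(1/s),\qquad\sum_{\delta_n<s}\sigma_n\delta_n\lesssim\lambda(s).
\end{equation}
Hence $\sum_n\sigma_n\min(Z,\delta_n)\lesssim\lambda(Z)$. By \eqref{levels}, it follows that $|S|\lesssim\lambda(Z)$, and that the terms of $S$ with $\mu\ne\mu_n$ add up to $O(\eps\lambda(Z))$.

Inserting \eqref{detune}, \eqref{wR}, \eqref{odderr} and \eqref{start} into \eqref{sys}, we find
\begin{equation}\label{red}
\begin{split}
\dot b&=\sum_ng_nP_nY_n+O(\eps\lambda(Z)),\\
\dot Y_n&=g_nb\bar P_n+O(\eps\sigma_nZ+\eps\lambda(Z)),\\
\dot P_n&=-g_nb\bar Y_n+O(\eps\sigma_nZ+\eps\delta_n).
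\end{split}
\end{equation}
Also, by \eqref{sys} and \eqref{odderr}, the derivatives of $|b|^2$ and of $Z^2-|b|^2$ are $2\RE(b\bar S)$ and $2\RE(\tilde b\bar S)$ respectively, up to $O(\eps Z\lambda(Z))$. Adding and subtracting gives
\begin{equation}\label{MR}
|\dot Z|\le C_1\lambda(Z),\qquad\Big|\frac d{dt}\big(2|b|^2-Z^2\big)\Big|\lesssim\eps Z\lambda(Z),
\end{equation}
where we take $C_1\ge1$. The second inequality is an approximate Manley--Rowe relation.

Define
$$J(t)=Z(0)+\int_0^t\lambda(Z(t'))\,dt' .$$
Then $Z\le C_1J$. We claim that, for a small constant $c_0>0$,
\begin{equation}\label{claim}
Z(t)>c_0J(t)\quad\text{whenever}\quad t\le1\ \text{and}\ J(t)\le\delta_{n_0}^2 .
\end{equation}
The implicit constants below do not depend on $c_0$. We choose $c_0$ first and $n_0$ afterwards.

Suppose that \eqref{claim} first fails at $t_1>0$. Put $J_1=J(t_1)$ and $\sigma=\log^\beta(1/J_1)$. Then $Z(t_1)=c_0J_1$ and $J_1\le\delta_{n_0}^2\le\eps$. Let $t_0\geq0$ be the first time at which $J\ge c_0J_1$. We have
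\begin{align}
&\sigma Z\lesssim\lambda(Z)\lesssim\sigma J_1\quad\text{on }[0,t_1],\qquad\int_0^{t_1}\lambda(Z)\,dt\le J_1,\label{past}\\
&Z\ge c_0^2J_1\ge J_1^2\quad\text{and}\quad\lambda(Z)\le2^\beta\sigma Z\quad\text{on }[t_0,t_1].\label{window}
\end{align}

\noindent{\bf Step 2: the size of $b$.} By \eqref{start}, $2|b(0)|^2\ge Z(0)^2$. Integrating \eqref{MR} gives
\begin{equation}\label{bsize}
2|b(t)|^2\ge Z(t)^2-C\eps J(t)^2\qquad(0\le t\le1).
\end{equation}
This inequality does not depend on the supposed failure of \eqref{claim}. It shows that $|b|\ge Z/2$ whenever $Z\ge c_0J$, and in particular on $[0,t_1]$.

\medskip\noindent{\bf Step 3: the phase of $b$.} Put
$$f=\sum_{\delta_n\ge J_1^2}g_nP_nY_n,\qquad H=\IM(\bar bf).$$
By \eqref{levels}, \eqref{lac}, \eqref{red} and \eqref{past}, on $[0,t_1]$ we have
$$|f|\lesssim\sigma Z,\qquad|\dot b-f|\lesssim\eps\lambda(Z)+\sigma J_1^2\lesssim\eps\sigma J_1,$$
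$$\dot f=b\sum_{\delta_n\ge J_1^2}g_n^2\big(|P_n|^2-|Y_n|^2\big)+O(\eps\sigma\lambda(Z)).$$
The last sum is real, so it does not contribute to $\dot H$. Thus
$$|\dot H|\lesssim|\dot b-f||f|+\eps\sigma Z\lambda(Z)\lesssim\eps\sigma J_1\lambda(Z).$$
By \eqref{start}, $|H(0)|\lesssim\eps\sigma J_1^2$. Therefore $|H|\lesssim\eps\sigma J_1^2$ on $[0,t_1]$. On $[t_0,t_1]$ we conclude from \eqref{window} that
\begin{equation}\label{phase}
\Big|\frac d{dt}\frac b{|b|}\Big|=\frac{|\IM(\bar b\dot b)|}{|b|^2}\le\frac{|H|+|b||\dot b-f|}{|b|^2}\lesssim c_0^{-4}\eps\sigma .
\end{equation}

\noindent{\bf Step 4: a mode of the datum which is still intact.} Since $\delta_{n_*}^2<Z(0)\le J_1\le\delta_{n_0}^2$, there is $m<n_*$ with $\delta_{m+1}^2<J_1\le\delta_m^2$. By \eqref{sizes}, $\sigma_m\sim\sigma$.

On $[0,t_1]$ we have $Z\lesssim\delta_m^2$. So \eqref{red} gives
$$|\dot P_m|\lesssim g_mZ^2+\eps\sigma_mZ+\eps\delta_m\lesssim\eps\delta_m .$$
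Hence $g_mP_m=\sigma_m(1+O(\eps))$, and $\dot Y_m=\sigma_mb+O(\eps\lambda(Z))$.

Consider $\Phi=\RE(\bar Y_m\,b/|b|)$, which satisfies $|\Phi|\le Z$. By \eqref{phase}, Step 2 and \eqref{window},
$$\dot\Phi=\sigma_m|b|+O\big(c_0^{-4}\eps\lambda(Z)\big)\ge c_1\lambda(Z)\quad\text{on }[t_0,t_1].$$
Here $c_1>0$ is independent of $c_0$, provided that $\eps$ is small in terms of $c_0$. Integration gives
\begin{equation}\label{key}
c_1\big(J_1-J(t_0)\big)\le c_0J_1+|\Phi(t_0)| .
\end{equation}

If $t_0>0$, then $J(t_0)=c_0J_1$ and $|\Phi(t_0)|\le C_1c_0J_1$. So \eqref{key} gives $c_1(1-c_0)\le(1+C_1)c_0$, which is false for small $c_0$.

If $t_0=0$, then $|\Phi(0)|\lesssim\eps J_1$. By \eqref{MR}, $Z(0)\le Z(t_1)+C_1(J_1-Z(0))$. Combining this with \eqref{key}, we get
$$J_1\le c_0J_1+(1+C_1)\big(J_1-Z(0)\big)\lesssim(c_0+\eps)J_1,$$
which is again false for small $c_0$ and $\eps$. This proves \eqref{claim}.

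\medskip\noindent{\bf Step 5: conclusion.} As long as $J\le\delta_{n_0}^2$, we have $Z\sim J$. Thus $\dot J\sim J\log^\beta(1/J)$, that is,
$$\frac d{dt}\big(\log(1/J)\big)^{1-\beta}\sim1 .$$
Since $n_*>n_0$, we have $J(0)\le\delta_{n_0}^3$. The upper bound therefore shows that $J\le\delta_{n_0}^2$ on an interval $[0,T]$ independent of $n_*$ and $\Lambda$.

On this interval the lower bound gives $(\log(1/J(t)))^{1-\beta}\gtrsim t$. Hence
$$J(t)\ge\exp\big(-Ct^{-1/(\beta-1)}\big)\ge\exp(-Ct^{-1/5}).$$
Finally, $|v(t,q)|\gtrsim J(t)$ by \eqref{start}, \eqref{claim} and \eqref{bsize}.
\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
We first remove the Galerkin cutoff. Fix $n_*$ and $h$. Since $d(k)\ge|k|/|\bc_{n_*}|$, the estimate \eqref{boot} bounds every Sobolev norm of the approximations on $[0,1]$, uniformly in $\Lambda$. A subsequence therefore converges, as $\Lambda\to\infty$, to a smooth solution $u_{n_*,h}$ of the equation with
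$$u_{n_*,h}(0)=2\sum_{n=n_0}^{n_*}a_n\cos\big((M_n+1)x+\mu_ny\big)+2h\cos2x .$$
The difference $w$ of two smooth solutions $u,\tilde u$ satisfies
$$\frac d{dt}\int w^2=-\frac12\int(u+\tilde u)_x\,w^2 .$$
Hence smooth solutions are unique, and $h\mapsto u_{n_*,h}$ is continuous into $C([0,1];L^2)$. By uniqueness, $u_{n_*,0}$ is $2\pi/r$-periodic in $x$. By Theorem \ref{growth}, $u_{n_*,\delta_{n_*}}$ satisfies \eqref{lower}.

Next we prove compactness as $n_*\to\infty$. For $k\in G^*$ we have
$$|\mu/\xi|\lesssim d(k)^5\xi^2 .$$
To see this, let $n$ be the largest index in a shortest representation of $k$; if there is none, then $\mu=0$. We have $|\mu|\lesssim d(k)M_n^3$, and by \eqref{word} either $d(k)>M_n^{0.9}$ or $|\xi|\ge M_n/2$. Both alternatives give the bound.

Proposition \ref{energy} gives both $|v|\le e^{-\phi}$ and $|v|\lesssim|\xi|^{-1/2}\log^\beta(2|\xi|)$. For $0\le s<\frac14$ we deduce that $|v|\lesssim_se^{-c_s\phi}|\xi|^{-2s}$ with $c_s>0$. By \eqref{sum},
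\begin{equation}\label{unif}
\sup_{n_*,\,h}\ \sup_{0\le t\le1}\ \sum_k\big(1+\xi^2+|\mu/\xi|\big)^s\,|\hat u_{n_*,h}(t,k)|<\infty,\qquad s<\tfrac14 .
\end{equation}
The weight $1+\xi^2+|\mu/\xi|$ has finite sublevel sets in the lattice. By the equation and the mass bound, each Fourier coefficient is Lipschitz in time, uniformly in $n_*$ and $h$. We apply the Arzel\`a--Ascoli theorem to each coefficient, and control the tails by \eqref{unif} with a slightly larger $s$.

It follows that, for any choice of $h_{n_*}\in[0,\delta_{n_*}]$, a subsequence of $u_{n_*,h_{n_*}}$ converges uniformly and in $C([0,1];E_s)$ for all $s<\frac14$. Since $\delta_{n_*}\to0$, the limit is a limit solution with datum \eqref{data}.

The choice $h_{n_*}=0$ gives $u^0$, and the choice $h_{n_*}=\delta_{n_*}$ gives $u^1$. For $0<\theta<1$, the intermediate value theorem provides $h_{n_*}$ with
$$|\hat u_{n_*,h_{n_*}}(T,q)|=\theta c\exp(-CT^{-1/5}).$$
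A corresponding limit $u^\theta$ satisfies the same identity. Hence the $u^\theta$, $0\le\theta\le1$, are pairwise distinct.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ill}]
By Proposition \ref{arith}, Theorem \ref{main} applies, and $\|u_0\|_X\to0$ as $n_0\to\infty$. The solutions $u^0$ and $u^1$ belong to $C([0,1];X)$, and $u^0(t)\ne u^1(t)$ for every $0<t\le T$. Both are limits of smooth solutions whose data converge to $u_0$ in $X$. An extension of $u(0)\mapsto u(t)$ which is continuous at $u_0$ would force $u^0(t)=u^1(t)$, a contradiction.
\end{proof}

\end{document}
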